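\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,mathtools,amssymb,amsthm,mathrsfs,enumitem,tikz-cd}

\theoremstyle{plain}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\setlist[enumerate]{label={\normalfont(\roman*)}}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\J}{\mathscr{J}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\MT}{\mathit{MT}}
\newcommand{\SI}{\mathsf{SI}}
\newcommand{\FI}{\mathsf{FI}}
\newcommand{\Lo}{\otimes^{\mathbf L}}
\DeclareMathOperator{\RHom}{RHom}
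\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\colim}{colim}

\title{The limit of the Johnson tower of the stable mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every prime \(p\), we prove that the mod \(p\) homology of the stable mapping class group, and that of its level \(p\) subgroup, is computed by the quotients by the mod \(p\) Johnson filtration. We deduce that the \(p\)-completed tower of infinite loop spaces attached to the ordinary Johnson filtration converges to the product of the Madsen--Weiss space with an explicit space from Hermitian \(K\)-theory. We also obtain a stable form of the pro-\(p\) congruence subgroup property for mapping class groups.
\end{abstract}

\section{Introduction and statement of results}

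Write \(\Gamma_{g,1}\) for the mapping class group of a compact oriented surface \(S_{g,1}\) of genus \(g\) with connected boundary, and \(\Gamma_\infty\) for the union of these groups. Madsen and Weiss \cite{MW} identified the plus construction \(B\Gamma_\infty^+\) with \(\Omega_0^\infty\mathit{MTSO}(2)\).

The group \(\Gamma_\infty\) acts faithfully on the free group \(\pi=\bigcup_g\pi_1(S_{g,1})\), and one can try to approximate it by its actions on nilpotent quotients of \(\pi\). The Johnson subgroup \(\I(k)\) is the kernel of the action on \(\pi/\gamma_{k+1}\pi\); put \(\Gamma_\infty(k)=\Gamma_\infty/\I(k)\). Zeman \cite{Ze} proved homological stability for the corresponding quotients of \(\Gamma_{g,1}\) and constructed a tower of infinite loop spaces
\begin{equation}\label{eq:tower}
B\Gamma_\infty^+\to\cdots\to B\Gamma_\infty(3)^+\to B\Gamma_\infty(2)^+\to B\Gamma_\infty(1)^+=B\Sp(\Z)^+ .
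\end{equation}
He asked for the homology of its terms and computed it rationally for \(k=2\). We determine what the tower converges to, at every prime.

Fix a prime \(p\). For a group \(G\), let \(D_kG=G\cap(1+I^k)\) be its Zassenhaus series, where \(I\subset\F_pG\) is the augmentation ideal. The \emph{mod \(p\) Johnson subgroup} \(\J(k)\) is the kernel of the action of \(\Gamma_\infty\) on \(\pi/D_{k+1}\pi\) (see \cite{Co}). Its intersection \(\J_{g,1}(k)\) with \(\Gamma_{g,1}\) has finite index, and \(\J_{g,1}(1)\) is the level \(p\) mapping class group.

\begin{lthm}\label{thm:A}
Let \(\J(1)\leqslant G\leqslant\Gamma_\infty\), and let \(M\) be an \(\F_pG\)-module on which \(\J(1)\) acts nilpotently. Then \(\J(k)\) acts trivially on \(M\) for large \(k\), and for every \(i\) the map
\[H_i(G;M)\to\{H_i(G/\J(k);M)\}_k\]
is a pro-isomorphism. In particular,
\[\colim_kH^*(\Gamma_\infty/\J(k);\F_p)\cong H^*(\Omega^\infty_0\mathit{MTSO}(2);\F_p).\]
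\end{lthm}

Thus every stable class, and every relation between stable classes, comes from the action on finite \(p\)-group quotients of surface groups. This is a stable, \(p\)-primary form of goodness in the sense of Serre.

The analogous statement for \(\Sp(\Z)\) is false. Write \(X^\wedge\) for the Bousfield--Kan \(p\)-completion of \(X\). The failure is measured by
\[\Phi_p=\operatorname{hofib}\Bigl((B\Sp(\Z)^+)^\wedge\to\holim_r(B\Sp(\Z/p^r)^+)^\wedge\Bigr),\]
which compares the symplectic \(K\)-theory of \(\Z\) with the continuous symplectic \(K\)-theory of \(\Z_p\). This space is the only obstruction to the convergence of \eqref{eq:tower}.

\begin{lthm}\label{thm:B}
For every prime \(p\), the map \((B\Gamma_\infty^+)^\wedge\to\holim_k(B(\Gamma_\infty/\J(k))^+)^\wedge\) is a weak equivalence. There is a homotopy cartesian square
\[
\begin{tikzcd}
\holim_k(B\Gamma_\infty(k)^+)^\wedge\ar[r]\ar[d]&(B\Gamma_\infty^+)^\wedge\ar[d]\\
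(B\Sp(\Z)^+)^\wedge\ar[r]&\holim_r(B\Sp(\Z/p^r)^+)^\wedge
\end{tikzcd}
\]
whose top arrow is left inverse to the map given by \eqref{eq:tower}. Consequently, as spaces,
\[\holim_k(B\Gamma_\infty(k)^+)^\wedge\simeq(\Omega_0^\infty\mathit{MTSO}(2))^\wedge\times\Phi_p .\]
\end{lthm}

Hain and Matsumoto \cite{HM} raised the problem of whether the relative pro-\(p\) completion of a mapping class group acts faithfully on the pro-\(p\) fundamental group of the surface. For \(\Gamma_{g,1}\), this asks whether every \(D_r\J_{g,1}(1)\) contains some \(\J_{g,1}(k)\). We show that the answer is stably positive.

\begin{lthm}\label{thm:C}
For every prime \(p\) and every \(r\), there are \(k\) and \(g_0\) such that
\[\J_{g,1}(k)\leqslant D_r\J_{g,1}(1)\qquad\text{for all }g\geqslant g_0 .\]
\end{lthm}

Our proof uses noetherianity and gives no bound on \(g_0\) in terms of \(r\). It does not settle the problem in a fixed genus.

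The closest earlier results concern the rational counterparts of Theorems~\ref{thm:A} and~\ref{thm:C}. Kupers and Randal-Williams \cite{KRW} and Felder, Naef and Willwacher \cite{FNW} showed that the Torelli Lie algebra, as presented by Hain \cite{Ha}, is stably Koszul. The stable kernel of the rational Johnson homomorphism was shown to be central in \cite{KRW} and was determined by Naef and Willwacher \cite{NW}. These arguments rest on complete reducibility and on graph complexes in characteristic zero, so we proceed differently.

The failure of Theorem~\ref{thm:A} is measured by the homology of \(\J(1)\) with coefficients in a completed group algebra. The Birman exact sequence shows that \(\Gamma_\infty\) acts trivially on this homology. That step is modelled on arguments of Suslin and Wodzicki \cite{SW} and of Calegari and Emerton \cite{CE} for linear groups, where the corresponding homology is non-zero. To show that it vanishes for surfaces, we let an acyclic group \(\Lambda\) act freely on a surface of infinite genus. Taking homotopy fixed points of \(\Lambda\) does not change a complex with trivial action on its homology. On the other hand, we prove that the homotopy fixed points on the chains of \(\J(1)\) have no homology in positive degrees. The reason is that the Madsen--Weiss theorem with a background space, in the form due to Galatius and Randal-Williams \cite{GRW}, expresses stable homology through a homology theory of that space, on which \(\Lambda\) acts freely.

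\paragraph{Outline of paper}
Section~\ref{s:nil} collects facts about nilpotent completion. Section~\ref{s:mat} proves a vanishing theorem for the homology of \(\Sp(\F_p)\), and Section~\ref{s:pol} studies polynomial representations of this group. Section~\ref{s:free} introduces \(\Lambda\) and proves the key Theorem~\ref{thm:key}. Theorems~\ref{thm:A} and~\ref{thm:C} are proved in Section~\ref{s:main}, and Theorem~\ref{thm:B} in Section~\ref{s:tower}.

\subsection{Notation}
We put \(\kk=\F_p\), \(\Gamma=\Gamma_\infty\) and \(L=\J(1)\). Modules, tensor products and homology are over \(\kk\) unless stated otherwise, and \(I\) is the augmentation ideal of the group algebra at hand. Complexes are graded homologically and viewed in the derived category. They are bounded below unless they arise from \(\RHom\) or a homotopy limit. We write \(C_*(G;X)=\kk\Lo_GX\).

A tower is \emph{pro-zero} if each term receives the zero map from some later term. A map of towers is a \emph{pro-isomorphism} if its kernel and cokernel are pro-zero. A map of towers of complexes is a \emph{pro-equivalence} if it is a pro-isomorphism on each homology group. It then induces an equivalence of homotopy limits.

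Symplectic spaces are non-degenerate and of at most countable dimension. For such a space \(A\), the group \(\Sp(A)\) is the union of the symplectic groups of its finite-dimensional symplectic subspaces. We put \(H=H_1(\pi)\) and \(\Sp=\Sp(H)=\Gamma/L\).

\section{Nilpotent completion}\label{s:nil}

A module is \emph{nilpotent} if a power of \(I\) kills it. A \emph{bounded \(p\)-group} is a nilpotent group whose exponent is a finite power of \(p\); equivalently, its Zassenhaus series terminates. Such groups are locally finite. A group with a faithful nilpotent module is a bounded \(p\)-group. This applies to \(L/\J(k)\), which acts on \(\kk\pi/I^{k+1}\).

For a complex \(X\) of \(Q\)-modules, put \(\widehat X_t=(\kk Q/I^t)\Lo_QX\). Its homology modules are nilpotent, and there is a natural map \(X\to\widehat X_t\).

\begin{lemma}\label{l:compl}
Let \(Q\) be the product of a bounded \(p\)-group and a finitely generated abelian group.
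\begin{enumerate}
\item If each homology module of \(X\) is nilpotent, then \(X\to\{\widehat X_t\}\) is a pro-equivalence.
\item For any \(X\) and any nilpotent module \(M\), the map \(M\Lo_QX\to\{M\Lo_Q\widehat X_t\}\) is a pro-equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
By d\'evissage, both parts follow once \(\{H_j(Q;\kk Q/I^t)\}_t\) is pro-zero for \(j>0\). This property passes to finite products by the K\"unneth theorem. It is clear for \(\Z\) and for finite groups of order prime to \(p\).

Now suppose \(D_kQ=1\), and put \(c=pkj\). We show that the transition map from \(t+c\) to \(t\) is zero. For this we may assume \(Q\) finite. By \cite{Q1}, the graded algebra \(\operatorname{gr}\kk Q\) is the restricted enveloping algebra of a Lie algebra concentrated in weights \(<k\). Its Poincar\'e--Birkhoff--Witt filtration has a truncated polynomial algebra as associated graded. Hence the \(j\)-th term of the minimal resolution of \(\kk\) over \(\operatorname{gr}\kk Q\) is generated in weights \(\leqslant c\).

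Lift this resolution to a filtered free resolution \(P_*\) over \(\kk Q\) with strict differentials. If \(x\in P_j\) and \(dx\in I^{t+c}P_{j-1}\), then \(dx=dy\) for some \(y\) of filtration \(\geqslant t+c\). Thus \(y\in I^tP_j\), and \(x-y\) is a boundary.
\end{proof}

\begin{lemma}\label{l:good}
Let \(G_1\geqslant G_2\geqslant\cdots\) be normal subgroups of \(G\) such that each \(Q_s=G/G_s\) is a bounded \(p\)-group. If \(\{H_j(G;\kk Q_s/I^s)\}_s\) is pro-zero for all \(j>0\), then \(H_*(G)\to\{H_*(Q_s)\}\) is a pro-isomorphism in each degree. This applies when \(G\) is free, of any rank, and \(G_s=D_sG\).
\end{lemma}
\begin{proof}
The completions of the complex \(C_*(G_s)\) of \(Q_s\)-modules are the complexes \((\kk Q_s/I^t)\Lo_G\kk\). By hypothesis, this system, indexed by \(s\) and \(t\), is pro-equivalent to \(\kk\). Apply \(C_*(Q_s;-)\) and use Lemma~\ref{l:compl}(ii). If \(G\) is free, then \(H_1(G;\kk G/I^s)=I^s/I^{s+1}\), and the transition maps vanish.
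\end{proof}

\section{Polynomial functions on matrices}\label{s:mat}

Fix a vector space \(U\). For a symplectic space \(A\), consider the abelian group \(E(A)=A\otimes A\otimes U\) and the \(\Sp(A)\)-modules
\[R_s(A)=\kk[E(A)]/I^s .\]
In finite dimensions, \(E(A)\) is a space of tuples of matrices under simultaneous conjugation, and \(R_s(A)\) is dual to the space of functions on it of degree \(<s\).

\begin{prop}\label{p:vanish}
For all \(j>0\) and \(s\geqslant1\), there is \(s'\geqslant s\), independent of \(U\), such that the map
\(H_j(\Sp;R_{s'}(H))\to H_j(\Sp;R_s(H))\)
is zero.
\end{prop}

For \(U=0\), this is the known fact that \(\Sp\) is acyclic mod \(p\). The general statement was suggested by the \(K\)-theory of power series rings \cite{LM}. We first treat large fields and then descend by Quillen's transfer argument \cite{Q2}.

We need two results on the algebraic group \(\mathbf G=\Sp_{2g}\) over \(\overline\kk\), both valid in every characteristic.
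\begin{enumerate}[label=(\alph*)]
\item The ring of polynomials on tuples of \(2g\times2g\) matrices has a good filtration as a \(\mathbf G\)-module. So it has no rational cohomology in positive degrees. Indeed, it has a good filtration for \(\mathrm{GL}_{2g}\) \cite[II.4]{Ja}, and restriction to \(\mathbf G\) preserves this property \cite{Do}.
\item For each \(j\) there is \(e\geqslant1\), independent of \(g\), with the following property. Let \(V\) be a finite-dimensional rational module whose weights \((\lambda_1,\ldots,\lambda_g)\) satisfy \(\sum|\lambda_i|\leqslant p^{n-2e}\), and let \(V^{(e)}\) be its Frobenius twist. Then \(H^j(\mathbf G;V^{(e)})\to H^j(\mathbf G(\F_{p^n});V^{(e)})\) is an isomorphism. This follows from \cite[Theorem 6.6]{CPSK}. The bounds there involve the root system only through the largest coefficient of the highest root and the exponent of the weight lattice modulo the root lattice, and both are at most \(2\).
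\end{enumerate}

\begin{lemma}\label{l:large}
Fix \(j>0\) and \(s\). For all large \(n\), with \(q=p^n\), and for all finite-dimensional \(A\) and \(U\), the map
\[H_j(\mathbf G(\F_q);\kk[E_q]/I^q)\to H_j(\mathbf G(\F_q);\kk[E_q]/I^s)\]
is zero. Here \(2g=\dim A\) and \(E_q=E(A)\otimes\F_q\).
\end{lemma}
\begin{proof}
Let \(\Pol_s\) be the space of functions \(E_q\to\overline\kk\) that annihilate \(I^s\). We show that \(\Pol_s\subset\Pol_q\) induces zero on \(H^j\).

The space \(\Pol_s\) is spanned by the products \(x_1^{p^{a_1}}\cdots x_r^{p^{a_r}}\), where \(r<s\), the \(x_i\) are linear forms and \(a_i\in\Z/n\). The scaling action of \(\F_q^\times\) splits it into summands indexed by \(\delta=\sum p^{a_i}\in\Z/(q-1)\). Fix one summand, and assume \(n\geqslant s\). The base \(p\) digits of \(\delta\) are obtained from the \(a_i\) by fewer than \(s\) cyclic carries, and fewer than \(s\) of them are non-zero. So all the exponents \(a_i\) occurring in this summand lie in one subset of \(\Z/n\) with at most \(s^2\) elements.

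Choose \(b\) with \(p^b\geqslant2sp^{2e}\), and let \(n\geqslant s^2(b+1)\). Then this subset misses \(b\) consecutive residues. The map \(\phi\mapsto\phi^p\) is an equivariant additive automorphism of \(\Pol_s\) and of \(\Pol_q\), and it shifts the exponents. We may therefore assume \(e\leqslant a_i<n-b+e\). The integer \(m=\sum p^{a_i-e}\) then satisfies \(2m\leqslant p^{n-2e}\). In particular \(p^em<q-1\), so \(m\) is determined by \(\delta\).

Let \(\mathcal O_m\) denote the homogeneous polynomials of degree \(m\) on \(E(A)\otimes\overline\kk\). Let \(V\subset\mathcal O_m\) be the \(\mathbf G\)-submodule spanned by the products \(\prod x_i^{p^{a_i-e}}\). Polynomials of degree \(<q\) are determined by their values on \(E_q\). So our summand is \(V^{(e)}\), and its inclusion in \(\Pol_q\) factors through \(\mathcal O_{p^em}\). By (b), each of its cohomology classes comes from \(H^j(\mathbf G;V^{(e)})\). By (a), each dies in \(\mathcal O_{p^em}\).
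\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:vanish}]
Choose a large odd \(n\) that is congruent to \(1\) modulo a power of \(p\) exceeding \(j+s\). Put \(q=p^n\) and \(s'=\max(q,ns)\). For finite-dimensional \(A\) and \(U\), let
\[\Delta_n\colon H_j(\Sp(A);R_{s'}(A))\to H_j(\Sp;R_s(H))\]
be induced by the \(n\)-fold block diagonal on both the group and the matrices. Let \(\Delta_1\) be induced by the inclusion. It suffices to show that \(\Delta_1=0\).

As \(n\) is odd, the trace form on \(\F_q\) has an orthonormal basis \cite{SL}. Thus the block diagonal is extension of scalars to \(\F_q\) followed by restriction of scalars. Lemma~\ref{l:large} gives \(\Delta_n=0\).

Block sum makes \(\mathcal H=H_*(\Sp;R_s(H))\) an augmented graded ring. A product of \(j+s\) homogeneous elements of its augmentation ideal vanishes if its degree is \(j\). Indeed, at least \(s\) of the factors have degree zero, and these are represented by elements of \(I\). Now \(\Delta_n\) is the composite
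\[H_j(\Sp(A);R_{s'}(A))\to H_*(\Sp(A);R_s(A))^{\otimes n}\xrightarrow{\iota^{\otimes n}}\mathcal H^{\otimes n}\to\mathcal H\]
of the coproduct, stabilisation and the product. Write \(\iota\) as the sum of the augmentation and a map \(\bar\iota\) into the augmentation ideal. Expanding gives \(\Delta_n=\sum_r\binom nr\bar\Delta_r\), where \(\bar\Delta_r\) is the analogous composite formed with \(\bar\iota^{\otimes r}\). We have \(\bar\Delta_r=0\) for \(r\geqslant j+s\), and \(\binom nr\equiv\binom1r\pmod p\) for smaller \(r\). Hence \(\Delta_1=\Delta_n=0\).
\end{proof}

\section{Polynomial modules of the symplectic group}\label{s:pol}

\subsection{Smooth modules and finite functors}
A vector in an \(\Sp\)-module is \emph{supported} on a finite-dimensional symplectic subspace \(A\subset H\) if it is fixed by \(\Sp(A^\perp)\). The module is \emph{smooth} if every vector has a support. Any isometric embedding \(\alpha\colon H\to H\) acts naturally on smooth modules: put \(\alpha v=gv\), where \(g\in\Sp\) agrees with \(\alpha\) on a support of \(v\).

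Let \(\SI\) be the category of finite-dimensional symplectic \(\kk\)-spaces and isometric embeddings. We use the following results of Putman and Sam.

\begin{thm}[{\cite[Theorems E, F, K and M]{PS}}]\label{thm:PS}
Let \((V_g)\) be a finitely generated \(\SI\)-module over \(\kk\). Then its submodules are finitely generated, the maps \(V_g\to V_{g+1}\) are eventually injective, and each \(H_i(\Sp_{2g}(\kk);V_g)\) stabilises. Moreover, for every \(j\) the \(\SI\)-module \((H_j(\J_{g,1}(1)))_g\) is finitely generated.
\end{thm}

In particular, finitely generated smooth modules are noetherian, and \(H_j(L)\) is one of them.

Functors on vector spaces are assumed to preserve filtered colimits. A functor is \emph{finite} if it is polynomial in the sense of Eilenberg and Mac Lane and preserves finite-dimensionality. A finite functor of degree \(\leqslant d\) has a finite filtration by subquotients of tensor powers of exponent \(\leqslant d\); see \cite{Ku}.

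\begin{defn}
Let \(\cP_d\) consist of the smooth modules that have a finite filtration by subquotients of the \(H^{\otimes e}\) with \(e\leqslant d\). Let \(\cP_{-1}=\{0\}\). A module is \emph{polynomial} if it lies in some \(\cP_d\).
\end{defn}

Each \(\cP_d\) is a Serre subcategory of the smooth modules, and \(\cP_d\otimes\cP_e\subset\cP_{d+e}\). The next lemma is a version of a theorem of Djament and Vespa \cite{DV}. We give a proof that includes \(p=2\).

\begin{lemma}\label{l:struct}
For every submodule \(V\subset H^{\otimes d}\), there is a subfunctor \(T\) of the \(d\)-th tensor power with \(V\subset T(H)\) and \(T(H)/V\in\cP_{d-1}\). Polynomial modules have finite length.
\end{lemma}
\begin{proof}
Let \(H^{\langle d\rangle}\subset H^{\otimes d}\) be spanned by the tensor products of pairwise orthogonal vectors. By multilinearity, we may take the vectors to be linearly independent.

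We first show by induction that \(H^{\otimes d}/H^{\langle d\rangle}\in\cP_{d-1}\). For \(d\leqslant1\) this quotient is zero. For \(d\geqslant2\) it is enough to exhibit \((H^{\langle d-1\rangle}\otimes H)/H^{\langle d\rangle}\) as a quotient of a sum of \(d-1\) copies of \(H^{\langle d-2\rangle}\). On the \(i\)-th copy, insert in positions \(i\) and \(d\) a hyperbolic pair \((a,b)\) orthogonal to the other vectors. If \((a',b')\) is a second such pair, orthogonal to the first, then
\[a\otimes b-a'\otimes b'=(a+a')\otimes(b-b')-a'\otimes b+a\otimes b'\]
is a sum of products of orthogonal vectors. Any two pairs are orthogonal to a common third one, so the insertion is well defined and equivariant. To see that the images span, consider \(x_1\otimes\cdots\otimes x_{d-1}\otimes y\) with the \(x_i\) independent and orthogonal. Write \(y\) as a sum of vectors each of which pairs non-trivially with at most one \(x_i\).

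Let \(\mathfrak S_d\) act on the right of tensors by permuting positions. For independent orthogonal vectors \(a_1,\ldots,a_d\), put
\[\fn=\{\xi\in\kk\mathfrak S_d\mid(a_1\otimes\cdots\otimes a_d)\xi\in V\}.\]
By Witt's theorem, this is a left ideal independent of the \(a_i\). Hence \(H^{\langle d\rangle}\fn\subset V\). Define
\[T(A)=\Bigl\{v\in A^{\otimes d}\Bigm|\textstyle\sum_\sigma\langle f_1\otimes\cdots\otimes f_d,v\sigma^{-1}\rangle\,\sigma\in\fn\text{ for all }f_1,\ldots,f_d\in A^*\Bigr\}.\]
This functor contains \(A\mapsto A^{\otimes d}\fn\), and both have \(d\)-th cross-effect \(\fn\) at \((\kk,\ldots,\kk)\). Their quotient therefore has degree \(<d\). With the previous paragraph, this gives \(T(H)/H^{\langle d\rangle}\fn\in\cP_{d-1}\).

To see that \(V\subset T(H)\), let \(v\in V\cap A^{\otimes d}\), with \(A\) finite-dimensional and symplectic. Let \(f_1,\ldots,f_d\in A^*\), and choose the \(a_i\) in \(A^\perp\). By Witt's theorem, there are \(g_i\in\Sp\) which fix all the \(a_j\) and send \(x\in A\) to \(x+f_i(x)a_i\). Then \(V\) contains
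\[(g_1-1)\cdots(g_d-1)v=(a_1\otimes\cdots\otimes a_d)\textstyle\sum_\sigma\langle f_1\otimes\cdots\otimes f_d,v\sigma^{-1}\rangle\,\sigma ,\]
as required.

Finally, there are only finitely many possible ideals \(\fn\). The submodules with a given \(\fn\) lie between \(H^{\langle d\rangle}\fn\) and \(T(H)\). Finite length follows by induction on \(d\).
\end{proof}

\begin{cor}\label{c:dev}
Let \(\mathcal C\subset\cP_d\) be a class with the two-out-of-three property for short exact sequences in \(\cP_d\). If \(\mathcal C\) contains \(\cP_{d-1}\), and contains \(T(H)\) for every finite functor \(T\) of degree \(\leqslant d\), then \(\mathcal C=\cP_d\).\qed
\end{cor}

\subsection{A criterion for polynomiality}
Fix an orthogonal decomposition \(H=W\oplus H'\) into infinite-dimensional summands, and put \(\Sp'=\Sp(H')\). If \(V\) is smooth, then \(H_i(\Sp';V)\) is a smooth \(\Sp(W)\)-module. We regard it as an \(\Sp\)-module through an isometric isomorphism \(\alpha\colon H\to W\). There is a natural equivariant map
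\[u\colon V\to H_0(\Sp';V),\qquad v\mapsto[\alpha v].\]
Djament \cite{Dj} uses a similar construction for congruence subgroups of linear groups.

\begin{lemma}\label{l:unit}
If \(V\in\cP_d\), then \(\ker u\), \(\operatorname{coker}u\) and the \(H_i(\Sp';V)\) with \(i>0\) lie in \(\cP_{d-1}\).
\end{lemma}
\begin{proof}
The assertion is that the cone of \(V\to C_*(\Sp';V)\) has homology in \(\cP_{d-1}\). By induction and Corollary~\ref{c:dev}, we may take \(V=T(H)\). Then \(V=T(W)\oplus T'(W,H')\), where \(T'\) has degree \(<d\) in \(W\). Since \(\Sp'\) is acyclic, the homology of the cone is \(H_*(\Sp';T'(W,H'))\). In each degree this is a functor of \(W\) of degree \(<d\), and it is finite by Theorem~\ref{thm:PS}.
\end{proof}

\begin{prop}\label{p:crit}
Let \(V\) be a finitely generated smooth module. If \(H_0(\Sp';V)\in\cP_d\), then \(V\in\cP_d\).
\end{prop}
\begin{proof}
We use induction on \(d\). For \(d=-1\), we must show that \(V\neq0\) implies \(H_0(\Sp';V)\neq0\). Passing to a quotient, assume that \(V\) is generated by one vector \(v\), supported on \(A\subset W\). Then \(H_0(\Sp';V)\) surjects onto
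\[H_0(\Sp(A^\perp);V)=\colim_{A'}H_0\bigl(\Sp(A');\,\kk\Sp(A\oplus A')v\bigr),\]
where \(A'\) runs over the finite-dimensional symplectic subspaces of \(A^\perp\).

A simple quotient of \(\kk\Sp(A\oplus A')v\) has a non-zero \(\Sp(A')\)-fixed vector. Simple \(\kk\Sp_{2g}(\kk)\)-modules are self-dual, by Steinberg's classification and because the Weyl group contains \(-1\). So this quotient has non-zero \(\Sp(A')\)-coinvariants. Each term of the colimit is therefore non-zero and finite-dimensional. If \(\dim A'\geqslant2\dim A\) and \(A'\subset A''\), then any embedding of \(A\) in \(A\oplus A''\) can be moved into \(A\oplus A'\) by \(\Sp(A'')\). Thus the transition maps are eventually surjective, and the colimit is non-zero.

Now let \(d\geqslant0\) and \(V_0=\ker u\), so that \(V/V_0\in\cP_d\). If \(v\in V_0\), then \(\alpha v\) dies in the coinvariants of \(\Sp(A')\) for some finite-dimensional \(A'\subset H'\). This \(A'\) is orthogonal to a support of \(\alpha v\). By Witt's theorem, some element of \(\Sp\) takes \(\alpha v\) to \(v\) and takes \(A'\) into \(H'\). So \(v\) itself dies in \(H_0(\Sp';V)\). It follows that \(H_0(\Sp';V_0)\) is a quotient of \(H_1(\Sp';V/V_0)\), which lies in \(\cP_{d-1}\) by Lemma~\ref{l:unit}. As \(V_0\) is finitely generated, induction gives \(V_0\in\cP_{d-1}\).
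\end{proof}

\section{Free actions of an acyclic group}\label{s:free}

\subsection{Homotopy fixed points}
Higman's group is an infinite acyclic group with a finite classifying space \cite{DyV}. Let \(\Lambda\) be the direct sum of countably many copies of it. Then \(\Lambda\) is countable, torsion-free and acyclic. For a complex of \(\Lambda\)-modules, put \(X^{h\Lambda}=\RHom_\Lambda(\kk,X)\).

\begin{lemma}\label{l:Lambda}
If \(\Lambda\) acts trivially on \(H_*(X)\), then \(X^{h\Lambda}\simeq X\). If the homology modules of \(X\) are free, then \(X^{h\Lambda}\simeq0\).
\end{lemma}
\begin{proof}
The functor commutes with the limit of the Postnikov tower, so we may assume that \(X\) is a module. The first claim is then acyclicity. For the second, let \(\Lambda_d\lhd\Lambda\) be the product of the first \(d\) copies. Since \(H^0(\Lambda_1;\kk\Lambda_1)=0\), the K\"unneth theorem and the finiteness of \(B\Lambda_d\) show that \(H^i(\Lambda_d;-)\) vanishes on free modules for \(i<d\). By the Hochschild--Serre spectral sequence, so does \(H^i(\Lambda;-)\), and \(d\) is arbitrary.
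\end{proof}

\begin{defn}
A complex \(X\) of \(\Lambda\)-modules is \emph{non-positive} if \(H_i((X\otimes V)^{h\Lambda})=0\) for all \(i>0\) and all \(\Lambda\)-modules \(V\).
\end{defn}

Modules are non-positive. The property is preserved by extensions, retracts, downward shifts and tensor products with modules. If \(X\to\{X_t\}\) is a pro-equivalence and all the \(X_t\) are non-positive, then so is \(X\).

Let \(\fa\) be the kernel of the augmentation \(\epsilon\colon\kk\Lambda\to\kk\). Let \(\eta\colon\kk\to\fa[1]\) be the connecting map, known as the Berstein--Schwarz class.

\begin{defn}
Let \(\Lambda\) act on a group \(G\). A complex \(X\) of \(G\rtimes\Lambda\)-modules is \emph{induced} if it is induced from \(G\). It is \emph{dispersed} if \(\eta^{\otimes d}\otimes\mathrm{id}_X=0\) for some \(d\).
\end{defn}

\begin{lemma}\label{l:disp}\leavevmode
\begin{enumerate}
\item Induced complexes are dispersed. Dispersed complexes are closed under shifts, cones, retracts and tensor products with arbitrary complexes.
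\item If \(X\) is dispersed, then \(C_*(G;X)^{h\Lambda}\simeq0\).
\item Let \(T\) be a polynomial functor from vector spaces to \(\Lambda\)-modules with \(T(0)=0\). Then \(T\) preserves induced modules and dispersed modules.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If \(X\) is induced, then \(\kk\Lambda\otimes X\to X\) splits. If \(\eta^{\otimes a}\) and \(\eta^{\otimes b}\) kill two terms of a triangle, then \(\eta^{\otimes(a+b)}\) kills the third. The other claims are immediate.

(ii) The fibre of \(\eta^{\otimes d}\) is a bounded complex \(P=(\kk\Lambda\otimes\fa^{\otimes(d-1)}\to\cdots\to\kk\Lambda)\) of free modules. So \(X\) is a retract of \(P\otimes X\), and \(C_*(G;X)\) is a retract of \(P\otimes C_*(G;X)\). Apply Lemma~\ref{l:Lambda}.

(iii) If \(M=\bigoplus_{\lambda\in\Lambda}\lambda M_1\) is induced, then \(T(M)\) is a sum of cross-effects indexed by the non-empty finite subsets of \(\Lambda\). The torsion-free group \(\Lambda\) permutes these subsets freely, so \(T(M)\) is induced.

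If \(M\) is dispersed, let \(P_\bullet\) be the simplicial module corresponding to \(P\). Applying \(T\) degreewise preserves weak equivalences of simplicial vector spaces. So \(T(M)\) is a retract of \(T(P_\bullet\otimes M)\) in the derived category. The normalised complex of the latter is bounded because \(T\) is polynomial \cite[\S4]{DP}, and its terms are retracts of induced modules.
\end{proof}

\subsection{A surface with a free action}
Take a one-ended oriented surface of infinite genus, with standard generators \(x_i,y_i\) of its fundamental group. Send each \(y_i\) to \(1\in\Lambda\), and send the \(x_i\) to a sequence in which every element of \(\Lambda\) occurs infinitely often. Let \(B\) be the resulting \(\Lambda\)-cover.

The handles with trivial monodromy show that \(B\) has infinite genus. It also has one end. Indeed, the preimage of the complement of each \(S_{g,1}\) is connected. The rest of \(B\) is covered by the translates of a compact connected set meeting this preimage, and only finitely many of them meet a given compact set.

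Form \(S\) from \(B\) by equivariant connected sum with tori along a closed discrete set consisting of infinitely many \(\Lambda\)-orbits. Let \(f\colon S\to B\) collapse the new handles. The surface \(S\) also has one end and infinite genus, so we may identify \(\Gamma\) with its compactly supported mapping class group. Then \(\Lambda\) acts on \(\Gamma\) by conjugation. On any compact subsurface with connected boundary, an element of \(\Lambda\) agrees with a compactly supported diffeomorphism. Hence \(\Lambda\) preserves each \(\J(k)\), and its action on \(H_j(L)\) is the natural action of isometries of \(H\) on a smooth module.

We now take the decomposition of Section~\ref{s:pol} to be
\[H=H_1(S)=W\oplus H',\qquad W=H_1(B),\qquad H'=\ker f_*=\bigoplus_{\lambda\in\Lambda}\lambda H'_1 .\]
Here \(H'_1\) is spanned by one new handle from each orbit, so it is infinite-dimensional. Let \(\Gamma'\leqslant\Gamma\) be the stabiliser of \(f_*\colon H\to W\). It fits into a \(\Lambda\)-equivariant extension
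\begin{equation}\label{eq:ext}
1\to L\to\Gamma'\to\Sp'\to1 .
\end{equation}

Let \(Y\) be the realisation of the simplicial set of \(\kk\)-linear combinations of singular simplices of \(B\) with coefficient sum \(1\). It is a \(K(W,1)\). There are natural maps \(B\to Y\) and \(C_*Y\to C_*B\), whose composite on chains is the identity.

Consider the space of maps \(S\to Y\) that agree with \(f\) outside a compact set. Its components are contractible and are distinguished by the induced maps \(H\to W\). Let \(\Map_f\) be the component of \(f\), and let \(\Diff'\) be the group of compactly supported diffeomorphisms preserving it. The components of \(\Diff'\) are contractible \cite{ES}, so the homotopy quotient of \(\Map_f\) by \(\Diff'\) is an equivariant model of \(B\Gamma'\).

\begin{lemma}\label{l:H'}
The \(\Gamma'\rtimes\Lambda\)-module \(H'\) is dispersed.
\end{lemma}
\begin{proof}
Evaluation \(S\times\Map_f\to Y\) is equivariant for \(\Diff'\rtimes\Lambda\), with \(\Diff'\) acting trivially on \(Y\). It gives a map \(C_*S\to C_*B\) of augmented complexes of \(\Gamma'\rtimes\Lambda\)-modules, with fibre \(H'[1]\). The surface \(B\) retracts equivariantly onto a graph with a free action, so \(C_*B\) is dispersed. The composite
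\[C_*S\to C_*S\otimes C_*S\to C_*S\otimes C_*B\]
is split by the augmentation of \(C_*B\). Thus \(C_*S\) is dispersed as well, and hence so is \(H'\).
\end{proof}

Write \(\MT=\mathit{MTSO}(2)\). For a space \(Y_0\), let \(\mathcal C(Y_0)\) be the cobordism category of oriented surfaces with a map to \(Y_0\). By \cite{GMTW}, there is a natural equivalence \(\Omega B\mathcal C(Y_0)\simeq\Omega^\infty(\MT\wedge Y_{0+})\). We use the two-dimensional case of \cite[Theorem 1.5]{GRW}, which implies the following. Let \(S_0\) be a compact connected oriented surface with non-empty boundary, and let \(S_0\to Y_0\) be a map to a connected space that is surjective on \(\pi_1\). Stabilise the component of \(S_0\) in \(\mathcal C(Y_0)(\emptyset,\partial S_0)\) by attaching infinitely many handles on which the map is constant. Then the canonical map to the corresponding component of the space of paths from \(\emptyset\) to \(\partial S_0\) in \(B\mathcal C(Y_0)\) becomes a homology equivalence.

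\begin{prop}\label{p:MW}
There is a homology equivalence \(B\Gamma'\to\Omega^\infty_0(\MT\wedge Y_+)\). It is coherently equivariant for \(\Lambda\), and for the compactly supported diffeomorphisms of \(B\) that are the identity near the new handles.
\end{prop}
\begin{proof}
Consider the directed poset consisting of \(\emptyset\) and the compact connected subsurfaces \(S_0\subset S\) with connected boundary, ordered by inclusion in the interior. The component of \((S_0,f)\) in \(\mathcal C(Y)(\emptyset,\partial S_0)\) classifies the subgroup of \(\Gamma'\) supported on \(S_0\). It maps to the space of paths from \(\emptyset\) to \(\partial S_0\). Take homotopy colimits over the poset. The source becomes \(B\Gamma'\). The target is equivalent to its term at the invariant object \(\emptyset\), which is \(\Omega B\mathcal C(Y)\). This construction is natural in the map \(S\to Y\), which gives the equivariance.

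Exhaust \(B\) by compact subsurfaces \(B_0\) with connected boundary avoiding the new handles. Let \(Y_0\subset Y\) be built from \(B_0\), and let \(S_0=f^{-1}(B_0)\). The quoted theorem applies to \(S_0\to Y_0\). The stabilisation can be carried out inside \(S\), since infinitely many collapsed handles lie outside \(S_0\). Every homology class, and every relation between classes, on either side is defined over some \(B_0\). The result follows.
\end{proof}

\begin{thm}\label{thm:poly}
For every \(j\), the \(\Sp\)-module \(H_j(L)\) is polynomial.
\end{thm}
\begin{proof}
By the Atiyah--Hirzebruch spectral sequence, each homotopy group of \(\MT\wedge K(W,1)_+\) is a polynomial functor of \(W\), finitely generated when \(W\) is finite. The Serre spectral sequences of the Postnikov tower then show that each homology group of \(\Omega_0^\infty(\MT\wedge K(W,1)_+)\) is a finite functor of \(W\). By Proposition~\ref{p:MW}, \(H_j(\Gamma')\) is a polynomial \(\Sp(W)\)-module.

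The spectral sequence \(H_a(\Sp';H_b(L))\Rightarrow H_{a+b}(\Gamma')\) of \eqref{eq:ext} is \(\Sp(W)\)-equivariant. Suppose that \(H_b(L)\) is polynomial for \(b<j\). By Lemma~\ref{l:unit}, so are all terms in the rows \(b<j\). Hence \(H_0(\Sp';H_j(L))\) is polynomial. Apply Theorem~\ref{thm:PS} and Proposition~\ref{p:crit}.
\end{proof}

\begin{prop}\label{p:Gamma'}
The complex \(C_*(\Gamma')\) is non-positive.
\end{prop}
\begin{proof}
Put \(X_r=\Omega_0^\infty(\Sigma^r\MT\wedge Y_+)\). We show, by descending induction on \(r\leqslant3\), that \(C_*(X_r^n)\) is non-positive for every cartesian power \(X_r^n\). The case \(r=0\), \(n=1\) is the claim.

We have \(X_3^n=\Omega^\infty\mathbf E\), where \(\mathbf E=(\Sigma^3\MT)^{\vee n}\wedge Y_+\) is connected. The Goodwillie tower of \(\Sigma^\infty\Omega^\infty\) \cite{AK} gives a pro-equivalence from \(\widetilde C_*(X_3^n)\) to a tower with layers \(((C_*\mathbf E)^{\otimes m})_{h\mathfrak S_m}\), \(m\geqslant1\). Let \(P\simeq C_*B\) be the cellular chain complex of an invariant spine of \(B\). The diagonal of \(Y\) and the map \(C_*Y\to C_*B\) make \(C_*\mathbf E\) a retract of \(C_*\mathbf E\otimes P\). Filter \(((C_*\mathbf E\otimes P)^{\otimes m})_{h\mathfrak S_m}\) by the degree in \(P^{\otimes m}\). Each of the finitely many quotients is a direct sum indexed by unordered \(m\)-tuples of cells, which \(\Lambda\) permutes freely. So the layers are dispersed, and \(C_*(X_3^n)\) is non-positive.

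Assume the claim for \(r+1\), and let \(\widetilde X\) be the universal cover of \(X=X_{r+1}\). The group \(Q=\pi_1(X^n)\) acts trivially on \(H_*(\widetilde X^n)\). It is the product of a finitely generated abelian group and a bounded \(p\)-group, because \(p\) kills the reduced integral homology of \(Y\). By Lemma~\ref{l:compl}(i), \(C_*(\widetilde X^n)\) is pro-equivalent to \(\{C_*(X^n;\kk Q/I^t)\}\). Each term is a finite extension of the complexes \(C_*(X^n)\otimes I^a/I^{a+1}\). So \(C_*(\widetilde X^n)\) is non-positive for all \(n\).

Finally, \(X_r^n=\Omega\widetilde X^n\). The Eilenberg--Moore tower of this loop space converges, since \(\widetilde X\) is simply connected. Its layers \(\widetilde C_*(\widetilde X^n)^{\otimes m}[-m]\) are downward shifts of retracts of \(C_*(\widetilde X^{nm})\), so they are non-positive.
\end{proof}

\subsection{The level \(p\) subgroup}
We now pass from \(\Gamma'\) to the kernel of \eqref{eq:ext}. The idea is to find coefficients for \(\Sp'\) that undo the effect of taking its homology, once homotopy fixed points of \(\Lambda\) are taken.

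\begin{thm}\label{thm:key}
The complex \(C_*(L)\) is non-positive.
\end{thm}
\begin{proof}
\emph{The coefficients.} Let \(\sigma_0\colon H'\to H'\otimes\kk\Lambda\) send \(v\in\lambda H'_1\) to \(v\otimes\lambda\). Using the form, regard \(E=H'\otimes H'\otimes\fa\) as a group of linear maps \(H'\to H'\otimes\kk\Lambda\). Put \(M=\sigma_0+E\). Every \(\sigma\in M\) is a section of \(\mathrm{id}\otimes\epsilon\). The group \(\Sp'\rtimes\Lambda\) acts on the affine space \(M\) by conjugation, and \(\Lambda\) fixes \(\sigma_0\). Filter \(\kk M\) by \(F^s=I^s\,\kk M\), where \(I\subset\kk E\). The coproduct \([\sigma]\mapsto[\sigma]\otimes[\sigma]\) respects this filtration.

We claim that
\begin{equation}\label{eq:M}
\{H_j(\Sp';\kk M/F^s)\}_s\text{ is pro-zero for }j>0 .
\end{equation}
Let \(H''\subset H'\) be spanned by \(H'_1\) and finitely many further handles. Then \(\sigma_0+H''\otimes H''\otimes\fa\) has an \(\Sp(H'')\)-fixed point, namely the section which is \(v\mapsto v\otimes1\) on \(H''\) and agrees with \(\sigma_0\) on the orthogonal complement. So Proposition~\ref{p:vanish} applies to it, with \(s'\) independent of \(H''\). Taking the union over \(H''\) proves \eqref{eq:M}.

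Let \(O=\kk[M/\Sp']\), with the quotient filtration. It is a coalgebra, coaugmented by \(\sigma_0\), with augmentation kernel \(\overline O=F^1O\). Let \(K\) be the reduced cobar complex of the \(O\)-comodule \(\kk M\), so that
\[K_{-i}=\kk M\otimes\overline O^{\otimes i}.\]
With the tensor product filtration, \(K\) is a filtered complex of \(\Sp'\rtimes\Lambda\)-modules, and \(K/F^s\) lies in degrees \((-s,0]\). For a complex \(X\) of \(\Sp'\rtimes\Lambda\)-modules, put
\[\Theta(X)=\holim_sC_*(\Sp';X\otimes K/F^s)^{h\Lambda}.\]
The invariant cycle \([\sigma_0]\in K_0\) gives a natural map
\begin{equation}\label{eq:Theta}
X^{h\Lambda}\to\Theta(X).
\end{equation}
By cofinality, we may compute \(\Theta\) by replacing \(K\) with its quotient in degrees \(\geqslant-t\), taking the limit over \(s\), and then the limit over \(t\). This allows us to argue with one \(K_{-i}\) at a time. Note that \(\{K_{-i}/F^s\}_s\) is pro-isomorphic to \(\{\kk M/F^s\otimes(\overline O/F^s)^{\otimes i}\}_s\).

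\emph{Step 1: \eqref{eq:Theta} is an equivalence if \(X\) is a module with trivial \(\Sp'\)-action.} By \eqref{eq:M}, we may replace \(C_*(\Sp';-)\) with coinvariants. The coinvariants of \(K\) form the cobar complex \(O\otimes\overline O^{\otimes\bullet}\). Its standard contraction onto \(\kk[\sigma_0]\) respects the filtration.

\emph{Step 2: both sides of \eqref{eq:Theta} vanish if \(X=T(H')\), with \(T\) as in Lemma~\ref{l:disp}(iii).} The left side vanishes because \(H'\), and hence \(T(H')\), is a free \(\Lambda\)-module. For the right side, consider the \(\Sp'\rtimes\Lambda\)-equivariant map
\[T(H')\otimes\kk M\to T(H'\otimes\kk\Lambda)\otimes\kk M,\qquad v\otimes[\sigma]\mapsto T(\sigma)v\otimes[\sigma].\]
It is split by \(T(\mathrm{id}\otimes\epsilon)\). If \(T\) has degree \(d\), then the linear extension of \(\sigma\mapsto T(\sigma)\) kills \(F^{d+1}\). So the displayed map lowers the filtration by at most \(d\). Therefore the transition map
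\[T(H')\otimes\kk M/F^{s+d}\to T(H')\otimes\kk M/F^s\]
factors through \(T(H'\otimes\kk\Lambda)\otimes\kk M/F^s\), which is induced from \(\Sp'\). Lemma~\ref{l:disp}(ii) gives \(\Theta(X)\simeq0\).

\emph{Step 3: \eqref{eq:Theta} is an equivalence for \(X=C_*(L)\otimes V\), where \(V\) is any \(\Lambda\)-module.} If \(T\) is a finite functor, then \(T(H)\otimes V\) is the sum of \(T(W)\otimes V\) and a module of the kind treated in Step 2. So \eqref{eq:Theta} is an equivalence for \(T(H)\otimes V\). Maps of smooth modules are automatically \(\Lambda\)-equivariant. By Corollary~\ref{c:dev}, we may thus replace \(T(H)\) with any polynomial module, in particular with \(H_j(L)\) by Theorem~\ref{thm:poly}. Both sides of \eqref{eq:Theta} commute with the limit of the Postnikov tower of \(C_*(L)\), which proves the claim.

\emph{Conclusion.} By Step 3 and \eqref{eq:ext},
\[(C_*(L)\otimes V)^{h\Lambda}\simeq\holim_sC_*(\Gamma';V\otimes K/F^s)^{h\Lambda}.\]
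The complex \(V\otimes K/F^s\) is a finite extension of complexes \((I^a/I^{a+1})\otimes V'[-i]\), where \(I\subset\kk E\), \(i\geqslant0\), and \(\Gamma'\) acts trivially on the module \(V'\). The terms with \(a=0\) contribute nothing in positive degrees, by Proposition~\ref{p:Gamma'}. For \(a>0\), the module \(I^a/I^{a+1}\) is a polynomial functor of \(E\) that vanishes at zero. By Lemma~\ref{l:H'}, \(E\) is dispersed as a \(\Gamma'\rtimes\Lambda\)-module. So these terms contribute nothing at all, by Lemma~\ref{l:disp}.
\end{proof}

\section{Homology of the groups \(\Gamma_\infty/\J(k)\)}\label{s:main}

Put \(A_s=\kk[L/\J(s)]/I^s\) and \(\cF_s=A_s\Lo_L\kk\). If \(P_*\) is a free resolution of \(\kk\) over \(\Gamma\rtimes\Lambda\), then this group acts on \(\cF_s=A_s\otimes_LP_*\) by
\[\gamma(a\otimes x)=\gamma a\gamma^{-1}\otimes\gamma x .\]
The subgroup \(L\) acts by left multiplication on \(A_s\), and \(\J(s)\) acts trivially. The formula \(x\mapsto1\otimes x\) defines an equivariant map \(\kk\to\cF_s\).

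Each quotient \(I^a/I^{a+1}\) of the filtration of \(A_s\) is a quotient of \(H_1(L)^{\otimes a}\). By Theorem~\ref{thm:poly}, the \(\Gamma\)-module \(H_j(\cF_s)\) therefore has a finite filtration by polynomial modules. In particular, it has finite length.

\subsection{Triviality of the action}
Let \(\Gamma^-\cong\Gamma\) be the subgroup supported away from the first handle. Define \(\pi^-\), \(L^-\), \(\J^-(k)\) and \(\cF^-_s\) accordingly. Cut the first handle along a non-separating arc, creating a second boundary component. By the Birman exact sequence \cite[\S4.2]{FM}, the mapping class group of the cut surface is a subgroup
\[N\rtimes\Gamma^-\leqslant\Gamma,\qquad N\cong\pi^-\times\Z .\]
Here \(N\) pushes the new boundary component around the surface, and \(\Z\) is generated by the Dehn twist \(T_c\) about that component.

We can write \(\pi=\langle c,t\rangle*\pi^-\), where \(c\) goes round the new boundary component and \(t\) crosses the arc once. For \(\phi\in N\) we have \(\phi(t)=wt\) with \(w\in\langle c\rangle*\pi^-\). The image of \(w\) in \(\pi^-\) is, up to inversion, the \(\pi^-\)-coordinate of \(\phi\). Also \(T_c(t)=c^{\pm1}t\).

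The group \(N\) acts nilpotently on \(H\). Hence \(NL\) acts nilpotently on each \(H_j(\cF_s)\), and \(NL/\J(k)\) is a bounded \(p\)-group. Put \(N_k=N\cap\J(k)\).

\begin{lemma}\label{l:N}\leavevmode
\begin{enumerate}
\item \(\Gamma\) is generated by \(N\) and the mapping class group \(\Gamma_{1,1}\) of the first handle.
\item The map \(H_*(N)\to\{H_*(N/N_k)\}\) is a pro-isomorphism in each degree.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Each Lickorish generator lies in \(N\rtimes\Gamma^-\) or in \(\Gamma_{1,1}\). Since \(\Gamma^-\) normalises \(\langle N,\Gamma_{1,1}\rangle\), this subgroup is normal in \(\Gamma\). It contains a non-separating twist, so it is all of \(\Gamma\).

(ii) By Lemma~\ref{l:good} and the K\"unneth theorem, it suffices to show that the filtrations \(\{N_k\}\) and \(\{D_kN\}\) are cofinal. Given \(r\), there is \(k\geqslant r\) with \(D_{k+1}N\leqslant N_r\), because \(N/N_r\) is a bounded \(p\)-group. Let \(\phi=(x,T_c^e)\in N_k\). The formula for \(\phi(t)\) shows that \(x\in D_{k+1}\pi^-\). So \((x,1)\in N_r\), and hence \(T_c^e\in N_r\). This forces \(c^e\in D_{r+1}\pi\), that is, \(e\in D_{r+1}\Z\). Thus \(N_k\leqslant D_{r+1}N\).
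\end{proof}

\begin{prop}\label{p:central}
For all \(j\) and \(s\), there is \(s'\) such that \(\Gamma\) acts trivially on the image of \(H_j(\cF_{s'})\to H_j(\cF_s)\).
\end{prop}
\begin{proof}
Every class in \(H_j(\cF_{s'})\) involves finitely many handles, so it is conjugate to a class coming from \(\cF^-_{s'}\). Such classes are fixed by \(\Gamma_{1,1}\). By Lemma~\ref{l:N}(i), it suffices to show that \(N\) fixes the image of \(H_j(\cF^-_{s'})\to H_j(\cF_s)\) for large \(s'\).

Let \(X=\tau_{\leqslant j}\cF_s\) and \(Q_k=L^-/\J^-(k)\). For \(k\geqslant s\), the group \((N/N_k)\rtimes Q_k\) acts on \(X\), with nilpotent homology modules. It is a bounded \(p\)-group, since it embeds in \(NL/\J(k)\times Q_k\). Hence the complex of \(Q_k\)-modules
\[X_k=\tau_{\geqslant0}\RHom_{N/N_k}(\kk,X)\]
has nilpotent homology modules. Here we use that a nilpotent group acts nilpotently on the homology of its normal subgroups \cite[Chapter II]{BK}. Define the complex \(X_\infty\) of \(L^-\)-modules in the same way, with \(N\) in place of \(N/N_k\).

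Let \(Z_k\) be the cone of \(X_k\to X_\infty\). By Lemma~\ref{l:N}(ii) and d\'evissage, for each \(k\) the map \(Z_k\to Z_{k'}\) is zero on homology for large \(k'\). These complexes have homology in degrees \([0,j+1]\), so a composite of \(j+2\) such maps is zero in the derived category. The map \(\kk\to X\) is \(N\rtimes L^-\)-equivariant, so over \(L^-\) it lifts to \(X_\infty\). By the above, it lifts further to some \(X_k\). By adjunction, the canonical map of complexes of \(Q_k\)-modules
\[C=C_*(\J^-(k))\to X\]
factors through \(X_k\).

The same map also factors as \(C\to\widehat C_r\xrightarrow{\nu}X\) for \(r\geqslant s\), where \(\widehat C_r=(\kk Q_k/I^r)\Lo_{L^-}\kk\) and \(\nu\) is induced by \(L^-\leqslant L\). Complete both factorisations over \(Q_k\). By Lemma~\ref{l:compl}(i), the complexes \(\widehat C_r\), \(X_k\) and \(X\) are unchanged up to pro-equivalence. By Lemma~\ref{l:compl}(ii), the map \(C\to\{\widehat C_r\}\) becomes a pro-equivalence. So, for large \(r\), the image of \(H_j(\nu)\) lies in the image of \(H_j(X_k)\), which is fixed by \(N\). Take \(s'=\max(k,r)\).
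\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put \(\cF=\holim_s\cF_s\). The modules \(H_j(\cF_s)\) have finite length, so their towers satisfy the Mittag-Leffler condition, and \(H_j(\cF)=\lim_sH_j(\cF_s)\). An element of \(\Lambda\) acts on any given class in \(H_j(\cF_s)\) as some element of \(\Gamma\) does. By Proposition~\ref{p:central}, \(\Lambda\) therefore acts trivially on \(H_*(\cF)\). Lemma~\ref{l:Lambda} gives
\[\cF\simeq\cF^{h\Lambda}\simeq\holim_s\cF_s^{h\Lambda}.\]
Each \(\cF_s\) is a finite extension of the complexes \(C_*(L)\otimes I^a/I^{a+1}\). By Theorem~\ref{thm:key}, the right side has no homology in positive degrees. So for \(j>0\), the Mittag-Leffler tower \(\{H_j(\cF_s)\}\) has limit zero, and is therefore pro-zero. Lemma~\ref{l:good} shows that
\begin{equation}\label{eq:L}
H_*(L)\to\{H_*(L/\J(k))\}
\end{equation}
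is a pro-isomorphism in each degree.

We next apply Stallings' argument to the exact sequence
\[H_2(L)\to H_2(L/\J(k))\to\J(k)/[L,\J(k)]\J(k)^p\to H_1(L)\to H_1(L/\J(k)).\]
By \eqref{eq:L}, the middle tower is pro-zero. That is, each \([L,\J(k)]\J(k)^p\) contains some \(\J(k')\). Induction on \(r\) now shows that
\begin{equation}\label{eq:csp}
\text{each }D_rL\text{ contains some }\J(k).
\end{equation}
In particular, \(\J(k)\) acts trivially on \(M\) for large \(k\). By d\'evissage, \eqref{eq:L} remains a pro-isomorphism with coefficients in \(M\). Comparing the Hochschild--Serre spectral sequences over \(G/L\) proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Write \(L_g=\J_{g,1}(1)\). For fixed \(i\), the groups \(D_iL_g/D_{i+1}L_g\) form an \(\SI\)-module. It is a quotient of the \(i\)-th free restricted Lie power of \(H_1(L_g)\), and hence a subquotient of \(H_1(L_g)^{\otimes i}\). Tensor products of finitely generated \(\SI\)-modules are finitely generated, because a subspace of dimension \(m\) lies in a symplectic subspace of dimension at most \(2m\). By Theorem~\ref{thm:PS}, our module is finitely generated and its structure maps are eventually injective. Applying this for all \(i<r\), we find that \(L_g\cap D_rL=D_rL_g\) for large \(g\). Now intersect \eqref{eq:csp} with \(L_g\).
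\end{proof}

\section{The limit of the tower}\label{s:tower}

\subsection{Two lemmas on towers}

\begin{lemma}\label{l:holim}
Suppose a map of towers of pointed connected spaces is a pro-isomorphism on each mod \(p\) homology group. Then it induces a weak equivalence between the homotopy limits of their \(p\)-completions.
\end{lemma}
\begin{proof}
The space \(X^\wedge\) is the totalisation of the cosimplicial space \(\widetilde\kk^{\bullet+1}X\), where \(\pi_*\widetilde\kk X=\widetilde H_*X\) \cite{BK}. For towers of connected simplicial abelian groups, a pro-isomorphism on homotopy groups is also one on homology groups, by Postnikov induction. So the given map is a pro-isomorphism on homotopy groups in each cosimplicial degree. Homotopy limits commute with totalisation.
\end{proof}

\begin{lemma}\label{l:fibre}
Let \(1\to\Delta_k\to G_k\to Q_k\to1\) be a tower of extensions with each \(G_k\) perfect. Suppose that, for all \(j\) and \(k\), the group \(Q_k\) fixes the image of \(H_j(\Delta_{k'})\to H_j(\Delta_k)\) for large \(k'\). Let \(F_k\) be the homotopy fibre of \(BG_k^+\to BQ_k^+\). Then \(\{B\Delta_k\}\to\{F_k\}\) is a pro-isomorphism on homology.
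\end{lemma}
\begin{proof}
Let \(Z_k\) be the cone of \(C_*(\Delta_k)\to C_*(F_k)\), as a complex of \(Q_k\)-modules. Plus constructions are acyclic maps, so \(C_*(Q_k;Z_k)\simeq0\). Suppose that \(\{H_iZ_k\}\) is pro-zero for \(i<n\). Then the tower of coinvariants of \(H_nZ_k\) is pro-zero. Thus \(\{H_nZ_k\}\) is pro-isomorphic to \(\{I^2H_nZ_k\}\). The latter is pro-zero, by the hypothesis and because \(Q_k\) acts trivially on \(H_*(F_k)\).
\end{proof}

\subsection{Comparison of the two filtrations}
Write \(\I=\I(1)\), \(\K(k)=\I\cap\J(k)\) and \(H_\Z=H_1(\pi;\Z)\). Note that \(\I(k)\leqslant\K(k)\).

\begin{prop}\label{p:compare}
The map \(\{\Gamma/\I(k)\}\to\{\Gamma/\K(k)\}\) is a pro-isomorphism on homology.
\end{prop}
\begin{proof}
By the spectral sequence over \(\Sp(\Z)\) and cofinality, it suffices to show that, for each fixed \(k\), the map
\[\I/\I(k)\to\{\I/\I(k)\K(l)\}_l\]
is a pro-isomorphism on homology. We use induction on \(k\). The passage from \(k\) to \(k+1\) is a map of central extensions. On the kernels it is \(Q\to Q/Q_l\), where \(Q=\I(k)/\I(k+1)\) and \(Q_l\) is the image of \(\I(k)\cap\J(l)\). We claim that the filtration \(\{Q_l\}\) is cofinal with \(\{p^rQ\}\).

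Each \(Q_l\) contains some \(p^rQ\), because \(L/\J(l)\) is a bounded \(p\)-group. Conversely, the Johnson homomorphism embeds \(Q\) in \(H_\Z^{\otimes(k+2)}\). This embedding is the colimit of an inclusion of finitely generated \(\FI\)-modules over \(\Z\) \cite[\S4]{Ze}. By noetherianity \cite{CEFN}, the torsion of its cokernel has finite exponent. So there is \(c\) such that \(Q\cap p^{r+c}H_\Z^{\otimes(k+2)}\subset p^rQ\) for all \(r\). The image of \(\pi\) in \((\Z/p^{r+c})\pi/I^{k+2}\) is a bounded \(p\)-group, so \(D_{l+1}\pi\) maps trivially to it for large \(l\). For such \(l\), we get \(Q_l\subset p^{r+c}H_\Z^{\otimes(k+2)}\). This proves the claim.

Finally, the tower \(\{H_*(\Z/p^r)\}_r\) is the sum of \(H_*(\Z)\) and a tower with zero transition maps. By the K\"unneth theorem and passage to filtered colimits, \(H_*(Q)\to\{H_*(Q/p^r)\}\) is a pro-isomorphism for every torsion-free abelian group \(Q\).
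\end{proof}

Let \(\Delta_k=\J(k)/\K(k)\), a normal subgroup of \(\Sp(\Z)\).

\begin{lemma}\label{l:Sp}
The \(\Delta_k\) are cofinal with the principal congruence subgroups \(\Sp(\Z,p^r)\). For all \(j\) and \(k\), the group \(\Sp(\Z)\) fixes the image of \(H_j(\Delta_{k'})\to H_j(\Delta_k)\) for large \(k'\).
\end{lemma}
\begin{proof}
For large \(k\), the group \(H_\Z/p^r\) is a quotient of \(\pi/D_{k+1}\pi\), so \(\Delta_k\leqslant\Sp(\Z,p^r)\). Each \(\Delta_k\) contains the \(p^r\)-th powers of all transvections for some \(r\), and these generate \(\Sp(\Z,p^r)\) \cite{BMS}.

The second assertion is the symplectic analogue of \cite{CE}. Let \(\overline N\rtimes\Sp^-(\Z)\) be the image of \(N\rtimes\Gamma^-\) in \(\Sp(\Z)\). Its level \(p^r\) subgroup is \(\overline N_r\rtimes\Sp^-(\Z,p^r)\), where \(\overline N_r\) is a central extension of \(p^rH_1(\pi^-;\Z)\) by \(p^r\Z\). The tower \(\{\widetilde H_*(\overline N_r)\}\) is pro-zero in each degree. So the projection to \(\Sp^-(\Z,p^r)\) is a pro-isomorphism on homology. This projection is invariant under conjugation by \(\overline N\). Hence \(\overline N\) fixes the image of \(H_j(\Sp^-(\Z,p^{r'}))\to H_j(\Sp(\Z,p^r))\) for large \(r'\). Conclude as in the first paragraph of the proof of Proposition~\ref{p:central}.
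\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The first assertion follows from Theorem~\ref{thm:A} and Lemma~\ref{l:holim}. For the second, consider the squares of perfect groups
\[
\begin{tikzcd}
\Gamma/\K(k)\ar[r]\ar[d]&\Gamma/\J(k)\ar[d]\\
\Sp(\Z)\ar[r]&\Sp(\Z)/\Delta_k .
\end{tikzcd}
\]
Both rows are surjective with kernel \(\Delta_k\). Apply \(B(-)^+\). By Lemmas~\ref{l:fibre} and~\ref{l:Sp}, the map between the towers of horizontal homotopy fibres is a pro-isomorphism on homology. Completion at \(p\) preserves fibre sequences with simply connected base \cite[II.5]{BK}. So Lemma~\ref{l:holim} shows that the homotopy limit of the completed squares is homotopy cartesian.

Its top left corner is \(\holim_k(B\Gamma_\infty(k)^+)^\wedge\), by Proposition~\ref{p:compare} and Lemma~\ref{l:holim}. Its top right corner is \((B\Gamma_\infty^+)^\wedge\), by the first assertion. Its bottom right corner is identified by Lemma~\ref{l:Sp}. All the groups in the top row are quotients of \(\Gamma\), so the map given by \eqref{eq:tower} is a section of the top arrow.

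The top left corner is an infinite loop space, because \eqref{eq:tower} consists of infinite loop maps \cite[Theorem B]{Ze}. Multiplying the section with the inclusion of the fibre \(\Phi_p\) gives a map from \((B\Gamma_\infty^+)^\wedge\times\Phi_p\) that is an isomorphism on homotopy groups. The Madsen--Weiss theorem identifies the first factor.
\end{proof}

\end{document}
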